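\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\A}{\mathcal A}
\newcommand{\Q}{\mathcal Q}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A mass gap at the threshold of scalar field collapse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the black hole threshold for the spherically symmetric Einstein
equations coupled to a real massless scalar field. Numerical work indicates that
the black hole mass tends to zero as the threshold is approached. We prove that
this is not always the case. There is a smooth asymptotically flat datum which is
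a $C^\infty$ limit both of data that disperse, and of data that form a black hole
containing any prescribed fraction, less than one, of the total mass. The proof
solves the equations backward in time from the axis, and relies on a monotonicity
formula which holds for solutions of any size.
\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the size of the black holes which form near the
threshold of gravitational collapse. The model is the Einstein--scalar field system
\[
\mathrm{Ric}=2\,d\phi\otimes d\phi,\qquad \Box\phi=0
\]
in $3+1$ dimensions and in spherical symmetry, with $\phi$ real. Christodoulou
proved that small data disperse \cite{C86} and that suitable large data form black
holes \cite{C91}. This raises the question whether black hole formation sets in at
infinitesimal mass, or whether there is a mass gap; see \cite{Biz}.

The question was studied numerically by Choptuik \cite{Ch}. Along the one parameter
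families he tested, the mass tends to zero like $(p-p_*)^{0.37}$. This continuous
transition is now the accepted picture for the model, while jumps of the mass are
associated with matter whose equations contain a length scale \cite{GHM}. To our
knowledge it has remained undecided whether the final mass must tend to zero when
smooth data approach the boundary of the dispersive set.

Our goal is to show that it need not. The mass can jump from zero to almost all
of the available mass, under perturbations which are arbitrarily small in $C^\infty$.

\subsection{Notations and the reduced equation}
We use the formulation in \cite{C86}. A bar denotes the radial average
$\bar F(r)=r^{-1}\int_0^rF$. In Bondi coordinates the metric is
\[
-g\bar g\,du^2-2g\,du\,dr+r^2d\sigma_{\mathbb S^2}.
\]
The unknown is $h=\partial_r(r\phi)$, and
\[
\phi=\bar h,\qquad \theta=h-\phi=r\partial_r\phi,\qquad r\partial_r\log g=\theta^2 .
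\]
With $m$ the Hawking mass, we set
\[
q=\frac g{\bar g},\qquad \mu=\frac{2m}r=1-\frac1q,\qquad b=\frac{\bar g}{2r},\qquad
G=\frac{g-\bar g}{2r}=(q-1)b\ge0 .
\]
For solutions with a regular axis the system is equivalent to
\begin{equation}\label{eq}
Dh=G\theta,\qquad D=\partial_u-\tfrac12\bar g\,\partial_r .
\end{equation}
The integral curves of $D$ are the ingoing light rays, which we simply call
\emph{rays}. The equation is invariant under scaling, under $h\mapsto c\pm h$,
and under reparametrizations of $u$ which preserve $g\,du$. If $g(u,\infty)=1$
then $u$ is Bondi time. If $g(u,0)=1$ then $u$ is proper time on the axis.

\subsection{Dispersion and collapse}
Initial data are given on an outgoing cone $u=const$, and are measured by
\[
\|h\|_a=\sup_{r\ge0}\ (1+r/a)^3|h|+(1+r/a)^4|a\,\partial_rh|,\qquad a>0.
\]
A classical solution is a $C^1$ solution of \eqref{eq} for which $\|h(u)\|_1$ is
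locally bounded. Its Bondi mass $M(u)=m(u,\infty)$ is nonincreasing.

\begin{definition}
Suppose that a datum has a classical solution for all positive Bondi times, and let
$M_f=\lim_{u\to\infty}M(u)$. The datum \emph{disperses} if $M_f=0$ and the spacetime
is future causally geodesically complete. It \emph{collapses} if $M_f>0$.
\end{definition}

In the second case a black hole of mass $M_f$ forms \cite{C87}, and the coordinates
cover its exterior. We will use the following result.

\begin{theorem}[Christodoulou \cite{C86}]\label{chr}
A $C^1$ datum $h_0$ with $\|h_0\|_1<\infty$ has a unique classical solution on an
interval of Bondi time whose length depends only on a bound for $\|h_0\|_1$.
If for some $a>0$ the norm $\|h_0\|_a$ is below a universal constant, then $h_0$ disperses.
\end{theorem}

\subsection{The main result}

\begin{theorem}\label{main}
Let $0<\eta<1$. There exist data $h_*,h_n^\flat,h_n^\sharp\in C^\infty([0,\infty))$,
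vanishing in a fixed neighborhood of $r=0$ and bounded in the norm $\|\cdot\|_1$, so that
\[
h_n^\flat\to h_*,\qquad h_n^\sharp\to h_*
\]
uniformly together with all derivatives, and the following hold:

(i) Each $h_n^\flat$ disperses.

(ii) Each $h_n^\sharp$ collapses, and $M_f(h_n^\sharp)\ge(1-\eta)M(h_*)>0$.

(iii) The datum $h_*$ forms a naked singularity, in the sense that the scalar
curvature on the axis becomes unbounded within finite Bondi time.
\end{theorem}

Thus $M_f$ has no continuous extension to the threshold. In particular there is no
bound $M_f\le C\,\mathrm{dist}^\gamma$ near $h_*$, where $\gamma>0$ and the distance to
the dispersive set is taken in any $C^k$ norm. The initial masses of both sequences
converge to $M(h_*)$, so the jump is not caused by mass arriving from infinity.

We remark that $h_*$ is very special. The theorem does not contradict Choptuik's
scaling law for generic families. Also, while rapidly converging subsequences of the
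two sequences lie on a smooth curve through $h_*$, we make no claim about the other
members of such a curve.

Much is known on either side of the threshold. Dispersion holds for data with small
total variation \cite{C93}, and for a class of data with small amplitude and large
variation, by work of Luk--Oh--Yang \cite{LOY}. Sharp decay rates were obtained by
Luk--Oh \cite{LO}. Naked singularities with data of limited regularity were
constructed in \cite{C94}. Their instability, which is due to the blueshift along
the past cone of the singularity, was proved in \cite{C99}. For their stability
under more regular perturbations see Zheng \cite{Z} and Singh--Zheng \cite{SZ}.

Concerning the threshold itself, Reiterer--Trubowitz \cite{RT} gave a computer
assisted construction of Choptuik's solution near the causal past of its singularity.
Cicortas--Kehle \cite{CK} constructed smooth exterior regions with a discretely
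self-similar profile. Neither work determines the fate of nearby data. Mass gaps are
known in other models: numerically for Yang--Mills and massive fields \cite{CCB},
\cite{BCG}, and rigorously for charged Vlasov matter \cite{KU} and in $2+1$
dimensions \cite{Ci}. In the latter setting, near-critical data are also constructed
in \cite{2d} by solving backward from a late cone.

Our proof has two parts. In Section~\ref{s:for} we show that a weak incoming wave
train of very short wavelength has two possible fates. On its own it passes through
the center and disperses. If it is preceded by a thin shell which forms a tiny black
hole, then it is absorbed almost entirely. As the shell shrinks the wave train has to
extend to smaller and smaller scales, so these data are not bounded in $C^1$.

The second part shows that both configurations evolve from uniformly smooth data on
an earlier cone. In Section~\ref{s:back} we solve backward in time with $\phi$
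prescribed on the axis. We find large oscillations of $\phi$ whose blueshift compresses
incoming waves almost as fast as the radius decreases. In Section~\ref{s:con} we
concatenate these, and arrange that the two backward solutions have the same limit.

\section{The forward evolution}\label{s:for}

In this section we give a criterion for dispersion and one for collapse.
Throughout the paper $C$ and $c$ are positive constants which may change from line to line.

\subsection{Basic identities}
From the definitions we have
\begin{equation}\label{id1}
\bar g_r=2G,\qquad 2r^2G=2mg=\int_0^rg\theta^2,\qquad 2m_r=\frac{\theta^2}q,\qquad
\mu\le\overline{\theta^2}=\overline{h^2}-\phi^2 .
\end{equation}
Set $\zeta=D\phi/b$ and $\partial_y=r\partial_r$. Averaging \eqref{eq} gives
$\bar g\zeta=\int_0^r\bar g\phi_r$. Then
\begin{equation}\label{id2}
\begin{gathered}
q_y=q(\theta^2+1-q),\qquad b_y=(q-2)b,\\
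G_y=qb\theta^2-2G,\qquad \zeta_y=\theta-(q-1)\zeta .
\end{gathered}
\end{equation}
Along rays we have the mass equation of \cite{C86}, its restatement in terms of $q$,
and the equation for $\theta$:
\begin{equation}\label{id3}
Dm=-\frac{r^2}g(D\phi)^2,\qquad D\log q=G-b\zeta^2,\qquad D\theta=G\theta-b\zeta .
\end{equation}
Differentiating \eqref{eq} yields
\begin{equation}\label{id4}
Dh_r=2Gh_r+(qb\theta^2-3G)\phi_r,\qquad \phi_r=r^{-2}\int_0^r r'h_r\,dr' .
\end{equation}
Finally, the infinitesimal distance $\lambda$ between neighboring rays satisfies
$D\log\lambda=-G$. All of this holds for any normalization of $u$. For the rest of
the section $u$ is Bondi time, rays are labeled by their radius $v$ at $u=0$, and
$\lambda=\partial_vr$.

\subsection{A criterion for dispersion}
We fix the modulus of continuity
\[
\omega(d)=\big(2+\log_+(1/d)\big)^{-1}.
\]
It is nondecreasing, $\omega^2/d$ and $\omega/d$ are nonincreasing, and
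$\int_0^1\omega(r)^2dr/r=1/2$.

\begin{proposition}\label{p:disp}
There is $\eps_0>0$ so that every smooth $h_0$ which is supported in $[0,2]$ and
satisfies $|h_0(r)-h_0(r')|\le\eps_0\,\omega(|r-r'|)$ disperses.
\end{proposition}

\begin{proof}
Let $\delta$ be a large fixed multiple of $\eps_0$. We make the bootstrap assumption
\begin{equation}\label{boot}
|h(u,r)-h(u,r')|\le\delta\,\omega(|r-r'|),\qquad |h|\le\delta(1+r)^{-2}.
\end{equation}
Then $\theta$ has modulus $2\delta\omega$, and $|\theta|\le C\delta\omega(r)/(1+r)$.
Hence $\frac12\le g\le1$, and
\[
G+qb\theta^2+r|G_r|\le C\delta^2W(r),\qquad W(r)=\frac{\omega(r)^2}{r(1+r)} .
\]
The function $W$ is decreasing and integrable, and rays have speed between $\frac14$
and $\frac12$. In particular $\frac12\le\lambda\le1$. Integrating \eqref{eq} gives
$|h|\le C(\eps_0+\delta^3)(1+r)^{-2}$. Next, we have
\[
|(G\theta)(r+d)-(G\theta)(r)|\le C\delta^3W(r)\,\omega(d).
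\]
For $d\le r$ this follows from the bound on $G_r$ and $d\,\omega(r)/r\le\omega(d)$.
For $d\ge r$ we estimate the two terms separately. Integrating along a pair of rays,
$h$ has modulus $C(\eps_0+\delta^3)\omega$. This closes \eqref{boot}.

Let $Z$ be the supremum of $(1+u+r)^4|h_r|$ over a compact interval of existence. Then
$|\phi_r|\le CZ(1+u)^{-2}(1+u+r)^{-2}$. On the ray $v$ we have $v\le u+r\le4v$, so that
$\int W(1+u)^{-2}du\le C(1+v)^{-2}$. Now \eqref{id4} gives $Z\le C\|h_0\|_1+C\delta^2Z$.
Thus $Z$ stays bounded and the solution is global. Moreover
$\|h(u)\|_{1+u}\le CZ(1+u)^{-3}$, so the second part of Theorem~\ref{chr} applies for large $u$.
\end{proof}

\subsection{A criterion for collapse}
In the next statement $I_0$ carries a thin shell, as in \cite{C91}. The other
intervals carry the wave train.

\begin{proposition}\label{p:coll}
Let $\delta>0$ be small, and let $h_0$ be smooth and compactly supported, with
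$\overline{h_0^2}\le\delta$. Let $I_0,\dots,I_N\subset(0,\infty)$ be nonoverlapping
intervals in increasing order, with $h_0=0$ to the left of $I_0$ and $\int_{I_j}h_0=0$. Set
\[
e_j=\int_{I_j}h_0^2,\qquad \EE_j=\sum_{i<j}e_i,\qquad H_j=\int_0^{\sup I_j}h_0^2 .
\]
Assume that $|I_0|\le\delta^2e_0$, and that for $j\ge1$
\begin{equation}\label{cell}
\sup_{I_j}|h_0|\le1,\qquad |I_j|^2H_j^2\le\delta^2e_j\EE_j^3 .
\end{equation}
Then $h_0$ collapses, and $2M_f\ge(1-C\delta)\sum e_j$ with a universal $C$.
\end{proposition}

\begin{proof}
Both $\lambda$ and, by \eqref{id3}, $\lambda q$ are nonincreasing along rays. So
$\lambda\le1$ and $\lambda q\le(1-\delta)^{-1}$. Also $D(\lambda\theta)=-\lambda D\phi$. Therefore
\begin{equation}\label{mv}
\begin{gathered}
\lambda\theta=h_0-B,\qquad B(u,v)=\phi(0,v)+\int_0^u\lambda D\phi\,du',\\
2\partial_vm=\frac{(\lambda\theta)^2}{\lambda q}\ge(1-\delta)(h_0-B)^2 .
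\end{gathered}
\end{equation}
For $v\in I_j$, Cauchy--Schwarz and the mass equation give
\begin{equation}\label{flux}
\int_0^u\sqrt\lambda\,|D\phi|\,du'
\le m(0,v)^{\frac12}\Big(\int_0^u\lambda q\,\frac{\bar g}{r^2}\,du'\Big)^{\frac12}
\le\Big(\frac{2H_j}{r(u,v)}\Big)^{\frac12}.
\end{equation}

Write $I_0=[v_0,v_1]$. Since $v_1\ge e_0/\delta$, we have $v_0>e_0$. As long as
$r(u,v_0)\ge e_0/2$, the bound \eqref{flux} gives $|B|\le3$ on $I_0$. Hence
$2m(u,v_1)\ge(1-C\delta)e_0$, and
\[
r(u,v_0)\ge r(u,v_1)-|I_0|>2m(u,v_1)-|I_0|\ge\tfrac34e_0 .
\]
By continuity these bounds hold throughout the existence interval.

It follows that $h$ and $G$ vanish for $r\le e_0/2$, while $g\le1$ and
$G\le M(0)r^{-2}$ elsewhere. On bounded time intervals Gronwall's inequality then
bounds $h$. Integrating \eqref{eq} and \eqref{id4} we get in turn $h=O(r^{-2})$,
$\theta=O(r^{-1})$, $h=O(r^{-3})$ and $h_r=O(r^{-4})$. So the solution exists for all Bondi times.

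We prove by induction that at all times $2m$ increases by at least $(1-C\delta)e_j$
across $I_j$. Let $j\ge1$, $\EE=\EE_j$ and $L=H_j/\EE\ge1$. On the rays of $I_j$ the
induction hypothesis gives $r>2m\ge\EE/2$. So the integral in \eqref{flux} is at most
$2\sqrt L$, and $|\lambda\theta|\le C\sqrt L$. From $G=mg/r^2$ we obtain
\[
|\partial_v\log G|=\lambda\Big|\frac{\theta^2}{2qm}+\frac{\theta^2-2}r\Big|\le\frac{CL}{\lambda\EE}.
\]
Since $D(1/\lambda)=G/\lambda$, it follows that
\[
|\partial_v\lambda|\le\lambda\int_0^u|\partial_vG|\,du'\le\frac{CL}{\EE}.
\]
The same bound holds for $\partial_v\phi=\lambda\theta/r$. Thus at each time the
oscillations of $\lambda$ and $\phi$ over $I_j$ are at most $\varpi=CL|I_j|/\EE$.
By \eqref{cell} we have $\varpi\le C\delta^2$.

Now compare the values of $B$ on two rays of $I_j$, marking the second by a prime.
We split the integrals at the first time when $\lambda\le\varpi$. Before that time we write
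\[
\lambda D\phi-\lambda'D\phi'=(\lambda-\lambda')D\phi+\lambda'D(\phi-\phi').
\]
For the first term we use $|\lambda-\lambda'|\le\sqrt{\varpi\lambda}$ and \eqref{flux}.
The second integrates by parts to $O(\varpi)$, because $\lambda'$ is monotone. After that
time $\lambda,\lambda'\le2\varpi$, and we apply \eqref{flux} on each ray. Altogether the
oscillation of $B$ over $I_j$ is at most $C\sqrt{L\varpi}$. So for some $B_0(u)$,
\[
\|B-B_0\|_{L^2(I_j)}\le CL|I_j|\,\EE^{-\frac12}\le C\delta\sqrt{e_j}.
\]
As $h_0$ has mean zero on $I_j$, we have $\|h_0-B_0\|_{L^2(I_j)}\ge\sqrt{e_j}$.
Then \eqref{mv} completes the induction.
\end{proof}

\section{The backward evolution}\label{s:back}

\subsection{Data on the axis}
From now on $s=-u$ and $g(s,0)=1$. We write $E=-D=\partial_s+\frac12\bar g\partial_r$,
and ``time'' refers to $s$. Rays now move outward with speed at least $\frac12$, and
\[
E\log r=b,\qquad E\log\lambda=G .
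\]
A new ray is emitted from the axis at each time, so the natural problem is
\begin{equation}\label{back}
Eh=G(\phi-h),\qquad h(s_0,r)=h_0(r),\qquad h(s,0)=\psi(s),
\end{equation}
where $s_0\ge0$. We always take $h_0$ and $\psi$ smooth, and equal to the same constant
near the corner. We extend $\psi$ by this constant to $s<s_0$.

The solution inside a ray depends only on the data which enter that region. Since
$G\ge0$ and $\phi$ is an average of $h$, it lies between the infimum and the supremum of
those data. Suppose that $h_0$ is constant on $[0,s_0/4]$. For $r\le s/4$ it follows that
the oscillation of $h(s)$ over $[0,r]$ is at most that of $\psi$ over $[s-2r,s]$. Hence
\begin{equation}\label{axis}
|\theta|,\ |\zeta|\le2r\sup_{[s/2,s]}|\psi'|,\qquad r\le s/4 .
\end{equation}

\begin{lemma}
The problem \eqref{back} has a unique smooth solution for $s\ge s_0$, $r\ge0$.
\end{lemma}

\begin{proof}
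It suffices to work in a bounded range of $r$, whose outer boundary requires no data.
We have $G\theta=\frac12r\bar g_r\phi_r$ and
$r\partial_r^{j+1}\bar F=\partial_r^jF-(j+1)\partial_r^j\bar F$. So the maps
$h\mapsto\bar g$ and $h\mapsto G\theta$ preserve $C^j$ for $j\ge1$, with bounds which are
linear in the top norm for $j\ge2$. They are Lipschitz in the uniform norm on bounded sets
of $C^1$. The usual iteration along rays gives a unique local solution, which continues
smoothly as long as its $C^1$ norm is bounded. By the maximum principle $h$ is bounded and
$\theta=O(r)$. So $g$, $G$ and $qb\theta^2$ are bounded. Then \eqref{id4}, the boundary
value $h_r(s,0)=-2\psi'$ and Gronwall's inequality bound $h_r$.
\end{proof}

\subsection{A monotonicity formula}
Our large data estimates are based on the quantity
\[
\Q=E\big(\log(g\lambda r^2)+2\mu\big)=E\log g+G+\frac{2b}q(1+\zeta^2).
\]

\begin{lemma}\label{l:mono}
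Every smooth solution satisfies
\[
\partial_y\Q=-\frac{2b}q\Big[(\theta-\zeta)^2+\Big(\theta\zeta-\frac q2\Big)^2+\frac34(q-2)^2\Big]\le0 .
\]
\end{lemma}

\begin{proof}
We have $\partial_yE=E\partial_y+(q-2)b\,\partial_y$ and $E\theta=b\zeta-G\theta$. Hence
$\partial_yE\log g=2b\theta\zeta-qb\theta^2$, and by \eqref{id2}
\begin{equation}\label{half}
\partial_y(E\log g+G)=2b(\theta\zeta+1-q).
\end{equation}
Also $\partial_y\log(b/q)=2q-3-\theta^2$. Therefore
\[
\begin{split}
\frac q{2b}\partial_y\Q&=q(\theta\zeta+1-q)+(1+\zeta^2)(2q-3-\theta^2)+2\theta\zeta-2(q-1)\zeta^2\\
&=-(\theta-\zeta)^2-\theta^2\zeta^2+q\theta\zeta-q^2+3q-3 .
\end{split}
\]
It remains to complete the squares.
\end{proof}

\begin{corollary}\label{c:ric}
Let $s_0>0$ and $K\ge4$. Assume that $h_0$ is constant on $[0,s_0/4]$, that
$g(s_0,r)\le2(1+r/s_0)$, and that $|\psi'|\le K/s$ on $[s_0,s_1]$. Then on this interval
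\[
g\le C(1+Kr/s),\qquad G\le CK/s .
\]
\end{corollary}

\begin{proof}
For $r\le s/K$, \eqref{axis} gives $|\theta|,|\zeta|\le4Kr/s$. So $g\le C$ and
$q-1\le C(Kr/s)^2$ there, which proves the claim in this region. Since $E\log g+G$ vanishes
on the axis, \eqref{half} shows that $\Q\le CK/s$ at $r=s/K$. By Lemma~\ref{l:mono} the same
holds for all larger $r$. There the function $qb=g/2r$ satisfies
\[
E\log(qb)=E\log g-b\le\Q-qb\le CK/s-qb .
\]
Rays enter the region $r\ge s/K$ with $sqb\le CK$, and this inequality preserves such a
bound. Finally $G\le qb$.
\end{proof}

\subsection{A comparison principle}
Set $\A=\overline{h^2}$. For a function $\HH(s,r)$ we define
\[
\mathcal L\HH=2rE\HH+\HH(s,0)+\int_0^r\bar g\,\partial_r\HH\,dr' .
\]
Our barriers will be continuous and piecewise smooth. At a corner, $E\HH$ denotes the
derivative from earlier times along the ray.

\begin{lemma}\label{l:comp}
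Assume that $\A<\HH$ initially, that $\psi^2<\HH(s,0)$, and that
\[
\mathcal L\HH+\int_0^r\mu\,\bar g_r\,dr'>\psi^2\qquad\text{for } r>0 .
\]
Then $\A<\HH$ at later times. The same holds in the region inside any ray.
\end{lemma}

\begin{proof}
By \eqref{back} we have $E(h^2)+Gh^2=G(\phi^2-\theta^2)$. Hence
\begin{equation}\label{energy}
E\int_0^rh^2\,dr'=\frac12\psi^2+\int_0^rG(\phi^2-\theta^2)\,dr' .
\end{equation}
Since $\phi^2\le\A-\mu$, this gives
$2rE\A\le\psi^2-\bar g\A+\int_0^r(\A-\mu)\bar g_r$. Consider a first point of contact
within a bounded range of $r$. There $E\A\ge E\HH$. Replacing $\A$ by $\HH$ on the right
and integrating by parts contradicts the hypothesis.
\end{proof}

A nonnegative function which is nondecreasing in $s$ and in $r$ satisfies
$\mathcal L\HH\ge\HH(s,0)$. Bounds on $\A$ control the metric, because
$\overline{\theta^2}\le\A$ and $\bar g(r)\ge\frac12g(r/2)$:
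\begin{equation}\label{Atog}
\log\frac{g(r)}{g(r_1)}\le\A(r)+\int_{r_1}^r\A\,\frac{dr'}{r'},\qquad q\le2e^{2\A}.
\end{equation}

\subsection{Axis data with large blueshift}
Let $\eta_0$ be a small universal constant. We say that a ray $r=r_\Gamma(s)$ is
\emph{quiet} at time $s$ if $r_\Gamma\le s$, the function $h(s)$ is equal to a constant
$c_0$ on $[0,s/4]$, and
\[
\int_0^{r_\Gamma}(h-c_0)^2\,dr\le\eta_0s .
\]

\begin{proposition}\label{p:burst}
For each $\tau>0$ there are $R\ge4$ and a smooth function $\Psi$ on $[1,R]$, vanishing
near $1$ and constant on $[R/2,R]$, with the following property. Let $h$ be any smooth
solution for $1\le s\le R$ with $h(s,0)=c_0\pm\Psi(s)$, and let $\Gamma$ be a ray which is
quiet at time $1$. Then $\Gamma$ is quiet at time $R$, and along $\Gamma$
\[
\int_1^RG\,ds\ge(1-4\tau)\log R .
\]
\end{proposition}

\begin{proof}
We may assume that $\tau<1/4$. We first find one good ray in a reference solution, and
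then make $\Gamma$ follow it.

\emph{Step 1: the reference solution.} Fix a smooth nondecreasing $\chi$ which equals $0$ on
$(-\infty,5/4]$ and $1$ on $[2,\infty)$. For large $A$, solve \eqref{back} with $s_0=1/2$,
$h_0=0$ and $\psi=A\chi$. Then $0\le h\le A$, so $q\le1+A^2$ by \eqref{id2}.
Corollary~\ref{c:ric} gives
\begin{equation}\label{ref}
G\le CA/s,\qquad qb\le C/r+CA/s .
\end{equation}
Let $r(s,t)$ be the ray emitted at time $t\in[1,2]$, and let
$\lambda(s,t)=-2\partial_tr=\exp\int_t^sG$. For $s\ge2$ we have $h=A$ inside the ray
$r(s,2)=s/2-1$. The rays under consideration fill a layer of thickness
\[
T(s)=\frac12\int_1^2\lambda(s,t)\,dt .
\]
On its inner boundary $\Q=2/(s-2)$. By Lemma~\ref{l:mono}, $g\lambda r^2\le C_A(s-2)^2$ in
the layer for $s\ge4$. Since $g\ge1$ and $r\ge(s-2)/2$, the function $T$ is bounded as $s\to\infty$.

Suppose that $S$ exceeds a large constant $S_\tau$ and that $T(S)\le S^{1-\tau}$. We claim that
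\begin{equation}\label{long}
\log S\ge cA .
\end{equation}
At time $S$ we have $\phi\ge A/2$ in the layer. On a ray with $t\le5/4$, at time $t+1/A$ we
have $\phi\le C$ and $r\ge1/(2A)$. Between these two times $\int b|\zeta|\,ds\ge A/4$ and
$\int b\,ds\le\log(2AS)$. By \eqref{id3} and Cauchy--Schwarz,
\[
\log\lambda(S,t)\ge\int b\zeta^2ds-\log(1+A^2)\ge\frac{A^2}{16\log(2AS)}-\log(1+A^2).
\]
Since $T(S)\le S$, this implies \eqref{long}.

Consequently $T(S_\tau)>S_\tau^{1-\tau}$ for large $A$. As $T$ is bounded, there is a later
time $S$ with $T(S)=S^{1-\tau}$, and it satisfies \eqref{long}. We fix this $S$.

\emph{Step 2: the choice of a ray.} Let $a(t)=\sup_{t\le s\le S}\lambda/(1+r)\ge1$.
We have $E(\lambda/(1+r))\le G\lambda/(1+r)$ and $\lambda\,dt=2|dr|$. So \eqref{ref} and \eqref{long} give
\[
\int_1^2a(t)\,dt\le CA\log^2S\le S^\tau .
\]
Hence there is $t_*\in[1,2]$ so that, with $a=a(t_*)$,
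\begin{equation}\label{good}
\lambda(S,t_*)\ge aS^{1-2\tau}.
\end{equation}
Set $\delta=S^{-\tau}/a$, $S'=S-t_*+2\delta$ and $R=S'/\delta\le aS^{1+\tau}$. By scaling we may
work on $[\delta,S']$ in place of $[1,R]$. There we define
\[
\Psi(s)=A\,\chi(s/\delta)\big(\chi(s+t_*-2\delta)-\chi(t_*)\big).
\]
Then $|\Psi'|\le CA$ and $|\Psi|\le CA\min(s,1)$.

\emph{Step 3: following the ray.} Let $h$ and $\Gamma$ be as in the statement. We may take
$c_0=0$ and the plus sign. Let $\Gamma_*$ be the ray emitted at time $2\delta$, and mark the
quantities on it by a star. Inside $\Gamma_*$, the solution agrees with the reference solution
inside the ray $t_*$, up to a time translation and an additive constant. Inside $\Gamma$,
Lemma~\ref{l:comp} gives
\[
\A\le\alpha(s):=5\eta_0+CA^2\min(s,1)^2 .
\]
For $\delta\le s\le3\delta$, as long as $r_\Gamma\le2s$, this and \eqref{axis} show that
$\log g\le CA^2\delta^2+8\alpha\le\log2$ inside $\Gamma$. Therefore $r_\Gamma\le s$ on this interval.

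For $s\ge3\delta$ we consider the layer between $\Gamma_*$ and $\Gamma$, under the bootstrap assumption
\begin{equation}\label{follow}
\int_{3\delta}^s\ \sup_{r_*\le r\le r_\Gamma}|G-G_*|\,ds'\le1 .
\end{equation}
Then $r_\Gamma-r_*\le C\delta\lambda_*$. By \eqref{energy}, the derivative of
$\int_{r_*}^{r_\Gamma}h^2$ is at most $\alpha$ times the derivative of $r_\Gamma-r_*$. Thus
\begin{equation}\label{layer}
\int_{r_*}^{r_\Gamma}(h^2+\theta^2)\,dr\le C\alpha\delta\lambda_* .
\end{equation}
We have $r_*\ge s/6$. By \eqref{ref} and the definition of $a$,
\[
\begin{aligned}
\delta\lambda_*/r_*&\le C\delta/s, &\qquad q_*b_*&\le C/s &\qquad&\text{if } s\le1/A,\\
\delta\lambda_*/r_*&\le CAS^{-\tau}, & q_*b_*&\le CA/s &&\text{if } s\ge1/A.
\end{aligned}
\]
In particular $g\le Cg_*$ in the layer. Using $2r^2G=\int_0^rg\theta^2$ and
$G_*=\mu_*q_*b_*\le\alpha q_*b_*$, we find that
\[
|G-G_*|\le C\alpha\,q_*b_*\,\delta\lambda_*/r_* .
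\]
So the left side of \eqref{follow} is at most
\[
C\int_{3\delta}^{1/A}(\eta_0+A^2s^2)\frac{\delta\,ds}{s^2}+CA^4S^{-\tau}\log(AS).
\]
This is less than $1/2$ if $\eta_0$ is small and $A$ is large. Hence \eqref{follow} holds up to time $S'$.

By \eqref{good}, along $\Gamma$ we get $\int G\ge\log(aS^{1-2\tau})-2\ge(1-4\tau)\log R$.
At time $S'$ we have $h=\Psi(S')$ for $r\le S/2-1$, and $r_\Gamma\le S/2+CS^{1-\tau}$.
By \eqref{layer} and the choice of $S$, the integral of $(h-\Psi(S'))^2$ inside $\Gamma$ is at
most $CA^2S^{1-\tau}$. So $\Gamma$ is quiet at time $S'$.
\end{proof}

\section{The construction of the data}\label{s:con}

\subsection{The field on the axis}
For each integer $k\ge2$ apply Proposition~\ref{p:burst} with $4\tau=1/k$, obtaining $R=R_k$
and $\Psi$. Define $\Psi_k$ on $(0,\infty)$ by
\[
\Psi_k(s)=\begin{cases}\Psi(s),&1\le s\le R,\\ \Psi(R)-\Psi(s/R),&R\le s\le R^2,\end{cases}
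\qquad \Psi_k(R^2s)=\Psi_k(s).
\]
This function is smooth and bounded, and it vanishes near $[1/2,1]$. It is not identically
zero, since $G=0$ for the zero solution.

We write $\kappa$ for large constants which depend only on $k$, and take them nondecreasing in
$k$. Only finitely many such functions of $k$ occur below, counting the reciprocals of small
constants. We fix a nondecreasing sequence $k(i)\to\infty$ which grows so slowly that for each of them
\begin{equation}\label{slow}
\kappa\le\log i\qquad\text{when $k=k(i)$ and $i$ is large.}
\end{equation}

Let $s_i=e^{-i^2}$. We call $[s_{i+1},s_i]$ the $i$-th \emph{epoch}, and in it we use $k=k(i)$.
Let $s_i'$ be the largest number of the form $s_{i+1}R_k^{2p}$, $p\in\mathbb N$, which is at
most $s_ie^{-\sqrt i}$. We set
\[
\psi(s)=\Psi_{k(i)}(s/s_{i+1})\quad\text{on }[s_{i+1},s_i'],\qquad \psi=0\quad\text{on }[s_i',s_i].
\]
The initial cone in Theorem~\ref{main} will be $s=s_*:=s_{i_0}$, with $i_0$ large. For $n>i_0$
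we write $\sigma=s_n$, and let $\psi_n$ be equal to $\psi$ on $[\sigma,s_*]$ and to zero on $[0,\sigma]$.

\subsection{Uniform bounds}
Along each ray we set
\[
\Lambda(s)=\exp\Big(-\int_s^{s_*}G\,ds'\Big)\le1 .
\]
This is the factor by which rays coming from the initial cone have been compressed.

\begin{proposition}\label{p:unif}
Let $h$ solve \eqref{back} on $[0,s_*]$ with axis data $\psi_n$, and with $h_0$ supported in
$[\sigma,2]$ and $\overline{h_0^2}\le\frac12\eta_0\omega^2$. If $i_0$ is large, then uniformly in $n$ and $h_0$:

(a) In each epoch $\A+q+g+sG\le\kappa$. For $s\le\sigma$ we have $\A+q+g\le C$.
For $r\ge\sqrt s$ we have $\A+q\le C$.

(b) The Bondi masses satisfy $M|_{s=s_*}\le M|_{s=0}+C\sqrt{s_*}$, with $C$ independent of $i_0$.
For $r\ge3$ we have $|h|\le Cr^{-3}$ and $|h_r|\le Cr^{-4}$.

(c) For every $\tau>0$ we have $\Lambda\le C_{\tau,i_0}(r+s+\sigma)^{1-\tau}$ when $r\le10$.
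\end{proposition}

\begin{proof}
Let $c_i=\eta_0(\frac12+\frac1i)$. We prove by descending induction that
\begin{equation}\label{ind}
\A(s_i,r)\le c_i\,\omega(r)^2,\qquad i_0\le i\le n .
\end{equation}
By Lemma~\ref{l:comp} the initial bound on $\A$ persists for $s\le\sigma$, which covers $i=n$.
Assume \eqref{ind} at time $s_{i+1}$. At that time $h=0$ for $r\le s/4$. In view of \eqref{Atog},
Corollary~\ref{c:ric} applies in the $i$-th epoch. It gives $sG\le\kappa$, and a constant
$1\le K\le\kappa$ so that $g\le Kr/s$ for $r\ge s$.

\emph{Step 1: decay in $r/s$.} Let $B=1+\sup\Psi_k^2$, $z_0=1/(25K)$ and $L=2K/z_0$.
We claim that for some $0<\nu\le1/4$ depending only on $k$,
\begin{equation}\label{bar1}
\A<c_{i+1}\omega^2+\HH_1,\qquad \HH_1=B\min\big(1,(Ls/r)^\nu\big).
\end{equation}
We apply Lemma~\ref{l:comp}. The first term makes a nonnegative contribution. For $r\le Ls$ we have
$\mathcal L\HH_1\ge B$, except possibly at the corner $r=Ls$. There we may compute $E$ on
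the outer branch, which is covered by the next case. For $r\ge Ls$ let $z=s\bar g/r\le K$.
If $re^{-t}\ge s$ and $t\ge0$, then
\[
\bar g(re^{-t})\le\frac rs\min(z,Ke^{-t})\le\frac rs\sqrt{zK}\,e^{-t/2}.
\]
It follows that
\begin{equation}\label{LH}
\mathcal L\HH_1\ge B+\nu\HH_1\frac rs\big(2-z-4\sqrt{zK}\big).
\end{equation}
If $z\le z_0$ the bracket exceeds $1$. If $z>z_0$ the last term is at least $-5K\nu Br/s$.
In this case $\bar g$ increases by at least $z_0r/(2s)$ on $[r/L,r]$. Since $\mu=\bar g_y/g$,
Cauchy--Schwarz gives
\[
\int_0^r\mu\bar g_r\,dr'\ge\frac s{Kr}\int_{r/L}^r\bar g_y^2\,\frac{dr'}{r'}
\ge\frac{z_0^2}{4K\log L}\,\frac rs .
\]
This dominates when $\nu$ is small, and \eqref{bar1} follows. Together with \eqref{Atog} and
\eqref{slow}, it gives the bounds for $\A$ and $q$ in (a), as well as
\begin{equation}\label{gweak}
g\le\kappa(1+r)^{1/4}.
\end{equation}

\emph{Step 2: decay where $\psi=0$.} By \eqref{gweak} there is $L\le L'\le\kappa$ so that
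$z\le z_0$ for $r\ge L's$. On $[s_i',s_i]$ we replace $\HH_1$ by
\[
\HH_2=B(s_i'/s)^{\nu'}\min\big(1,(L's/r)^\nu\big),\qquad \nu'=\nu/(4L').
\]
On the inner branch $\mathcal L\HH_2\ge(1-2L'\nu')\HH_2>0$. On the outer branch, the computation
leading to \eqref{LH} gives $\mathcal L\HH_2\ge(\nu-2\nu')\HH_2\,r/s>0$. Hence
\begin{equation}\label{bar2}
\A<c_{i+1}\omega^2+\HH_2 .
\end{equation}
At time $s_i$ we have $\HH_2\le Be^{-\nu'\sqrt i}\le i^{-10}$ by \eqref{slow}. Also $h=0$ for
$r\le s_i/4$, while $\omega^2\ge ci^{-4}$ for $r\ge s_i/4$. This closes the induction \eqref{ind}.

\emph{Step 3: large $r$.} Integrating by parts in $\bar g\zeta=\int_0^r\bar g\phi_r$ gives
$|\zeta|\le2\sup|\phi|\le\kappa$. So $Em=\bar g\zeta^2/(4q)\le\kappa g$. By \eqref{slow}, the
constants $\kappa$ at time $s$ are at most $\log(1/s)$, which is integrable. Then \eqref{gweak}
gives $m\le C(1+r)^{1/4}$. For $r\ge1$ we have $\theta^2=2qm_r\le Cm_r$, so that
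$\int_1^\infty\theta^2dr/r\le C$. This completes (a), and the mass bound in (b) follows.

We now know that $G=mg/r^2\le C\log(1/s)r^{-2}$, and that rays move by less than $1$. A ray which
reaches $r\ge3$ thus starts where $h_0=0$, and $h$ is bounded on it. Integrating \eqref{back} and
\eqref{id4} gives in turn $h=O(r^{-2})$, $\theta=O(r^{-1})$, $h=O(r^{-3})$ and $h_r=O(r^{-4})$.

\emph{Step 4: the blueshift.} For $s_je^{-\sqrt j/2}\le s\le s_j$ we have $h=0$ on $r\le s/4$.
So \eqref{bar2} and \eqref{Atog} give $g\le3/2$ for $r\le1$. For smaller $s$ we use $g\le\log(1/s)$.
Thus during $[0,s_j]$ a ray in $r\le1$ moves by at most $\frac78s_j$.

Consider a point with $r+s+\sigma\le s_{i+1}$, where $i>i_0$. The ray through it satisfies
$r\le s_j$ at time $s_j$, for all $i_0\le j\le i$. By \eqref{ind} it is quiet at these times.
In each epoch $j<i$, repeated use of Proposition~\ref{p:burst} gives
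\[
\int_{s_{j+1}}^{s_j}G\,ds\ge\Big(1-\frac1{k(j)}\Big)\log\frac{s_j'}{s_{j+1}}=(2-o(1))j .
\]
Hence $\Lambda\le C\exp(-(1-o(1))i^2)$. Taking the largest admissible $i$ we obtain (c).
If there is no such $i$, then (c) follows from $\Lambda\le1$.
\end{proof}

\subsection{The data at $s=0$}
We need two data, one with a collapsing shell and one without, whose backward evolutions are
close. We have no uniform stability estimate for that evolution. Instead we make the two data
agree to high order, in the sense of Chen's iterated integrals \cite{Chen}. For a function $H$
on $[0,T]$, the iterated integrals of order $p$ are the numbers
\[
\int_{0<x_1<\dots<x_p<T}H(x_1)^{i_1}\cdots H(x_p)^{i_p}\,dx,\qquad i_1,\dots,i_p\in\{0,1,2\}.
\]
Fix $F\in C_c^\infty(0,1)$ with $\int F=0$ and $\int F^2=1$.

\begin{lemma}\label{l:sig}
For each $J\ge1$ there is $0<\gamma_J\le1/4$ so that for all $0<t\le\gamma_J$ there are
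$H^\flat,H^\sharp\in C_c^\infty(0,1)$ with the same iterated integrals up to order $J$, and
\[
\|H^\flat\|_{C^1}\le1,\qquad \|H^\sharp\|_{L^2}\le1,\qquad
H^\sharp(x)=\sqrt{\gamma_J/t}\,F(x/t)\ \text{ on }[0,t].
\]
Their $C^j$ norms are at most $C_{J,j}t^{-j-1}$.
\end{lemma}

\begin{proof}
The iterated integrals up to order $J$ are the components of the endpoint $\Sigma(H)$ of the solution to
\[
\Sigma'=\Sigma\,(\mathbf e_0+H\mathbf e_1+H^2\mathbf e_2),\qquad\Sigma(0)=1,
\]
in the truncated tensor algebra over $\mathbb R^3$. This endpoint lies in the free nilpotent group
$\mathcal G$ of step $J$, and concatenation of functions corresponds to the product in $\mathcal G$.

We use Krener's lemma \cite{Kr}. If a set of vectors generates the Lie algebra of a group of
dimension $p$, then one can choose $Y_1,\dots,Y_p$ in that set so that
$(t_1,\dots,t_p)\mapsto\exp(t_1Y_1)\cdots\exp(t_pY_p)$ has rank $p$ at some point with all
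$t_i>0$ and $\sum t_i<1/2$. We apply it to the vectors $\mathbf e_0+\xi\mathbf e_1+\xi^2\mathbf e_2$
with $\xi\in\{-1,0,1\}$, which span $\mathbb R^3$.

The product above is $\Sigma$ of a step function with values $\xi_i$ on intervals of lengths $t_i$.
Replace each step by $\xi_i\beta(x/t_i)$, where $\beta\in C_c^\infty(0,1)$ takes values in $[0,1]$
and is close to $1$ in $L^1$. The map remains polynomial in $(t_i)$, with nearby coefficients, so it
still has rank $p$. Multiplying the function by a small constant composes the map with an
automorphism of $\mathcal G$. We obtain a family of functions on intervals of length less than
$1/2$, bounded in each $C^j$ and with $C^1$ norm at most $1$. The image of this family under
$\Sigma$ contains a neighborhood of $\Sigma(H_1)$ for some member $H_1$.

Let $H_0=\sqrt{\gamma_J/t}\,F(x/t)$ on $[0,t]$. Since $\int(1+|H_0|+H_0^2)\le3\gamma_J$, the element
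$\Sigma(H_0)$ is close to the identity if $\gamma_J$ is small. Then
$\Sigma(H_0)\Sigma(H_1)=\Sigma(H^\flat)$ for some member $H^\flat$ of the family. Let $H^\sharp$ be
$H_0$ followed by $H_1$. The two intervals of definition have the same length, as this is an
iterated integral. We extend both functions by zero to $[0,1]$.
\end{proof}

From now on $n$ is large. Constants $\kappa$ refer to $k=k(n)$ unless an epoch is specified, and
$X=\log(1/\sigma)=n^2$. Rays starting at $s=0$ are labeled by their initial radius $v$, and
$\lambda=\partial_vr$.

We first select the position of the shell. Consider the solution with axis data $\psi_n$ and
$h_0=0$. It has $G=0$ for $s\le\sigma$, and $G\le\kappa/s$ afterwards. Since
$E(\lambda/r)\le G\lambda/r$ and $\lambda\,dv=dr$, we get
$\int_\sigma^{2\sigma}\sup_s(\lambda/r)\,dv\le\kappa X^2$. So there is $v_0\in[\sigma,2\sigma]$ with
\begin{equation}\label{v0}
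\sup_{0\le s\le s_*}\frac\lambda r(s,v_0)\le\frac{\kappa X^2}\sigma .
\end{equation}
This bound remains valid for every $h_0$ which vanishes on $[0,v_0]$.

Let $P\ge k$ be an integer depending only on $k$, to be chosen in Section~\ref{ss:diff}. Put
$J=P^2$, and let $\ell$ be the dyadic number with $\frac12\sigma^{1+1/P}<\ell\le\sigma^{1+1/P}$.
Let $\eps>0$ be small, and write $a_d=\eps\,\omega(d)$. We define $h_0^\flat$ and $h_0^\sharp$,
supported in $[v_0,v_0+1]$, as follows.

For each dyadic $d$ with $\ell\le d\le1/2$, divide $v_0+[d,2d]$ into $\lceil a_d^{-8}\rceil$ equal
cells. On each cell both data are equal to $a_d$ times the affinely rescaled copy of $F$.
On $v_0+[0,\ell]$ we set
\[
h_0^{\flat}(r)=a_\ell H^{\flat}\Big(\frac{r-v_0}\ell\Big),\qquad
h_0^{\sharp}(r)=a_\ell H^{\sharp}\Big(\frac{r-v_0}\ell\Big),
\]
using Lemma~\ref{l:sig} with $t=\gamma_Ja_\ell^3$.

\begin{lemma}\label{l:data}
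For small $\eps$ and large $n$, both data satisfy the hypotheses of Proposition~\ref{p:unif}.
For all $j\ge0$ and $\tau>0$, uniformly in $n$,
\begin{equation}\label{symb}
|\partial_r^jh_0|\le C_{j,\tau,\eps}\,r^{-j-\tau}.
\end{equation}
Under the forward evolution $h_0^\flat$ disperses, while $h_0^\sharp$ collapses with
\begin{equation}\label{final}
2M_f\ge(1-C\sqrt\eps)\int(h_0^\sharp)^2\,dr\ge c\eps^2 .
\end{equation}
\end{lemma}

\begin{proof}
By construction $\overline{h_0^2}\le C\eps^2\omega^2$. For $r\ge4\sigma$, the cells near $r$ have
length comparable to $r$ up to a power of $\log(2/r)$. For $r\le4\sigma$ we use
$\ell=\sigma^{1+o(1)}$ and $t=\sigma^{o(1)}$, together with \eqref{slow} applied to
$\max_{j\le k}C_{J,j}$. This proves \eqref{symb}.

The function $h_0^\flat$ is a sum of bumps with disjoint supports. A bump of height $a_d$ and
width $w$ has increments at most $Ca_d\min(1,x/w)\le Ca_d\,\omega(x)/\omega(w)$ over distance $x$.
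Here $w\ge\frac12da_d^8$, so $\omega(d)/\omega(w)\le C\log(1/\eps)$. Thus $h_0^\flat$ has modulus
$C\eps\log(1/\eps)\,\omega$, and Proposition~\ref{p:disp} applies.

For $h_0^\sharp$ we use Proposition~\ref{p:coll} with $\delta=C\sqrt\eps$. We take
$I_0=v_0+[0,t\ell]$, and let the other $I_j$ be the cells. Then $e_0=\gamma_Ja_\ell^2\ell$ and
$|I_0|=a_\ell e_0$. By \eqref{slow} we also have $e_0\ge a_\ell^3\ell$. For a cell in $v_0+[d,2d]$,
\[
e_j=a_d^2|I_j|,\qquad |I_j|\le a_d^8d,\qquad H_j\le Ca_d^2d,\qquad \EE_j\ge ca_d^3d .
\]
The last bound comes from $I_0$ if $d=\ell$, and from the preceding dyadic block otherwise.
These imply \eqref{cell}. Finally $\sum e_j\ge c\eps^2$, and this sum differs from
$\int(h_0^\sharp)^2$ by at most $\ell$. So \eqref{final} holds for large $n$.
\end{proof}

\subsection{Higher regularity}
Let $h^\flat,h^\sharp$ be the solutions of \eqref{back} with axis data $\psi_n$ and with the data
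above. In the next two lemmas $\eps$ and $i_0$ are fixed.

\begin{lemma}\label{l:reg}
Both solutions satisfy $|\partial_r^jh|\le C_j(1+r)^{-j}$ for all $j\ge0$, uniformly in $n$ and
locally uniformly in $s\in(0,s_*]$.
\end{lemma}

\begin{proof}
Let $w_j=\partial_r^jh$ and $W_j=r^jw_j$. For $j\ge1$ we have
\begin{equation}\label{wj}
Ew_j=-(j+1)Gw_j+b\,r^{-j}\mathcal P_j(q,\theta,W_1,\dots,W_{j-1}).
\end{equation}
Here $\mathcal P_j$ is a polynomial, and in each of its monomials the indices of the factors $W_i$
add up to at most $j-1$. For $j=1$ this is \eqref{id4}. The induction step follows from
$\partial_rE=E\partial_r+G\partial_r$, from \eqref{id2}, and from $\theta_y=W_1-\theta$ and
$\partial_yW_i=W_{i+1}+iW_i$.

On a ray which ends at $r\ge3$ the data vanish, and $q$, $\theta$ and $\int b\,ds$ are bounded.
So \eqref{wj} bounds each $W_j$. Consider the other rays. Those emitted after time $s_*/2$ carry
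$h=0$. On each remaining ray we choose a starting point.

If the ray has label $v\ge\sigma$, we start at $s=0$. If it has label $v<\sigma$, or is emitted at a
time $t\le\sigma/2$, we start at $s=\sigma$, where all $w_j$ vanish. If it is emitted at a time
$t>\sigma/2$, we start at $s=2t$. Up to that time the solution inside the ray is determined by
$\psi_n$ on $[t,2t]$. After rescaling, this is either zero or a piece of the profile $\Psi_k$ of the
current epoch. By periodicity, $t^j|w_j|\le\kappa$ there for $j\le k$, with the constant of that epoch.

In all cases, by \eqref{symb} and \eqref{slow}, we have $|W_j|\le C_{j,\tau}r^{-\tau}$ at the
starting point. From then on $r\ge\frac14\max(s,\sigma)$. So Proposition~\ref{p:unif}(c) gives
\begin{equation}\label{Lr}
\Lambda\le C_\tau r^{1-\tau}\qquad\text{for all }\tau>0 .
\end{equation}
Write $V\lessapprox1$ if $|V|\le C_\tau\Lambda^{-\tau}$ for every $\tau>0$, uniformly in $n$ and in
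the ray. By \eqref{Lr} we have $\Lambda/r\lessapprox1$ and $\log(1/r)\lessapprox1$. Also
$q,\phi\lessapprox1$ by Proposition~\ref{p:unif}(a), since $\log(1/s)\le2\log(1/r)$ when $r\le\sqrt s$.

Suppose that $E(\Lambda V)=b\Lambda Y$ with $Y\lessapprox1$, and that $V\lessapprox1$ at the starting
point. Then $V\lessapprox1$ along the ray. Indeed, $\Lambda$ is nondecreasing and $b\,ds=dr/r$, so by \eqref{Lr}
\[
\int^sb\Lambda^{1-\tau}ds'\le\Lambda(s)^{1-2\tau}\int\Lambda^\tau\frac{dr}r\le C_\tau\Lambda(s)^{1-2\tau}
\]
for small $\tau$. We apply this to $V_j=\Lambda^jw_j=(\Lambda/r)^jW_j$, which satisfy
\[
E(\Lambda V_0)=b\Lambda(q-1)\phi,\qquad E(\Lambda V_j)=b\Lambda\,(\Lambda/r)^j\mathcal P_j .
\]
The expression $(\Lambda/r)^j\mathcal P_j$ is a polynomial in $\Lambda/r,q,\theta,V_1,\dots,V_{j-1}$.
By induction $V_j\lessapprox1$ for all $j$. Finally, Proposition~\ref{p:unif}(a) bounds $\Lambda$
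from below when $s$ is bounded away from zero.
\end{proof}

\subsection{The difference of the two solutions}\label{ss:diff}

\begin{lemma}\label{l:diff}
If $P$ is sufficiently large in terms of $k$, then $h^\sharp(s_*,r)-h^\flat(s_*,r)\to0$ as
$n\to\infty$, for every $r$.
\end{lemma}

\begin{proof}
The two solutions agree inside the ray $v_0$. Outside it we regard
\[
Z(v)=(\log r,\ \log g,\ \log\bar g,\ \phi)(\cdot,v)
\]
as an element of $C([0,s_*])^4$. With $\theta=h-\phi$, it solves
\begin{equation}\label{ode}
\begin{gathered}
\partial_vZ=\frac\lambda r\,(1,\ \theta^2,\ q-1,\ \theta),\\
\lambda=\exp\int_0^sG,\qquad \lambda h=h_0(v)+\int_0^s\lambda G\phi .
\end{gathered}
\end{equation}
As $G$ and $q$ are functions of $Z$, this is an ordinary differential equation of the form
\[
\partial_vZ=Y_0(Z)+h_0(v)Y_1(Z)+h_0(v)^2Y_2(Z).
\]

We first cross the interval $[v_0,v_0+\ell]$. On the ray $v_0$ we have $q+|\phi|\le\kappa$ and
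$\int qb\,ds\le\kappa X$. Consider the complex ball of radius $(\kappa X)^{-1}$ about $Z(v_0)$,
with a larger $\kappa$. On this ball $\log\lambda$ changes by at most $1$, and
$|h|\le C|h_0|+\kappa X$. By \eqref{v0}, the fields $Y_i$ are holomorphic there and bounded by
$\kappa X^4/\sigma$. The integral of $1+|h_0|+h_0^2$ over our interval is at most $3\ell$. So both
solutions stay in the ball of half the radius, and in particular this interval of rays has
thickness $o(1)$ at $s=s_*$.

We iterate the integral form of the equation $J+1$ times. The terms of order at most $J$ are linear
combinations of iterated integrals of $h_0$, with coefficients depending only on $Z(v_0)$. By
Lemma~\ref{l:sig} they are the same for both solutions. Bounding the remainder by Cauchy's
estimates and using \eqref{slow}, we get for large $n$
\[
\|Z^\sharp(v_0+\ell)-Z^\flat(v_0+\ell)\|\le C_J\big(\kappa X^5\sigma^{1/P}\big)^{J+1}\le\sigma^P .
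\]

For $v\ge v_0+\ell$ the two data agree and $|h_0|\le1$. So $|h|+|\phi|+q\le\kappa$, with $\kappa$
independent of $P$. At each $(s,v)$ let
\[
U=|Z^\sharp-Z^\flat|,\qquad V=|\log\lambda^\sharp-\log\lambda^\flat|+|h^\sharp-h^\flat| .
\]
Then $V=0$ at $s=0$. Let $r$ refer to $h^\flat$, and take derivatives in the coordinates $(s,v)$.
As long as $U+V\le1$, \eqref{ode} and \eqref{back} give
\[
|\partial_vU|\le\kappa_1(U+V)\,\partial_v\log r,\qquad |\partial_sV|\le\kappa_1(U+V)\,\partial_s\log r,
\]
where $\kappa_1$ depends only on $k$ and not on $P$. Put $N=8\kappa_1$. Since $r\ge\sigma$,
integrating these inequalities improves the bootstrap bound
\[
U+V\le4\sigma^P(r/\sigma)^N
\]
by a factor of two. We choose $P\ge\max(k,N+2)$. On any fixed bounded range of $r$, the right side
then tends to zero by \eqref{slow}, and the bootstrap closes. So on rays with the same label, both
the radii and the values of $h$ differ by $o(1)$. The Lipschitz bound in Lemma~\ref{l:reg}
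concludes the proof.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $\eps$ small in terms of $\eta$, and then $i_0$ so large that $\sqrt{s_*}\le\eps^3$.
For large $n$ set
\[
h_n^\flat=h^\flat(s_*,\cdot),\qquad h_n^\sharp=h^\sharp(s_*,\cdot).
\]
These vanish for $r\le s_*/4$. By Proposition~\ref{p:unif}(b) and Lemma~\ref{l:reg} they are
bounded in $\|\cdot\|_1$, and along a subsequence they converge uniformly with all derivatives.
By Lemma~\ref{l:diff} they have the same limit $h_*$.

After passing to Bondi time, the backward solutions are classical solutions of \eqref{eq}. By
uniqueness, the forward evolutions of $h_n^\flat$ and $h_n^\sharp$ reach $h_0^\flat$ and
$h_0^\sharp$ in finite Bondi time. Lemma~\ref{l:data} now gives (i), and shows that $h_n^\sharp$
collapses. By \eqref{id1} and Proposition~\ref{p:unif}(b),
\[
2M(h_n^\sharp)\le\int(h_0^\sharp)^2\,dr+C\eps^3 .
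\]
With \eqref{final} this yields $M_f(h_n^\sharp)\ge(1-C\sqrt\eps)M(h_n^\sharp)$ and
$M(h_n^\sharp)\ge c\eps^2$. Since $2M=\int\theta^2/q\,dr$, dominated convergence gives
$M(h_n^\sharp)\to M(h_*)$. This proves (ii) for large $n$.

Finally, by Lemma~\ref{l:reg} a subsequence of the backward solutions converges for $0<s\le s_*$ to
a smooth classical solution. It has datum $h_*$ and axis values $\psi$. The total Bondi time is
\[
\int_0^{s_*}g(s,\infty)\,ds\le\int_0^{s_*}\log(1/s)\,ds<\infty .
\]
The scalar curvature on the axis is $-2\psi'(s)^2$. As $\Psi_k$ is not constant, \eqref{slow} shows
that $\sup|\psi'|\ge(s_i\log i)^{-1}$ in the $i$-th epoch. This proves (iii).
\end{proof}

\end{document}
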